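\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[A combinatorial proof of Donaldson's theorem]{Correction terms from grid diagrams and a combinatorial proof of Donaldson's theorem}
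\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use grid diagrams to define a correction term for every rational homology three-sphere. We prove by elementary means that it is a topological invariant, and that it satisfies the Ozsv\'ath-Szab\'o inequality for negative definite cobordisms. This gives a proof of Donaldson's diagonalization theorem which uses neither gauge theory nor holomorphic curves.
\end{abstract}


\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OS1} associate several Floer homology groups to a closed oriented three-manifold by counting holomorphic disks. One of them, $HF^-$, is a module over a polynomial ring. For a rational homology sphere with a $\spinc$ structure, the top degree of a non-torsion element of this module is a rational number called the correction term. Correction terms satisfy an inequality under negative definite cobordisms \cite{OS2}, like the earlier invariant of Fr{\o}yshov \cite{Fr}. Together with a theorem of Elkies on lattices \cite{El}, this inequality implies Donaldson's theorem \cite{D1,D2} that a definite intersection form of a closed smooth four-manifold is diagonalizable.

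Sarkar and Wang \cite{SW} showed that the simplest group, $\widehat{HF}$, can be computed by counting bigons and squares. They asked for an extension to the other versions, and for a proof of invariance that avoids holomorphic disks. Manolescu, Ozsv\'ath and Thurston \cite{MOT} gave a combinatorial description of $HF^-$, whose invariance is deduced from the holomorphic theory. Combinatorial proofs of invariance are known for $\widehat{HF}$ (\cite{OSS1,Zh}), and for the Floer complexes of links in the three-sphere (\cite{MOS,MOST}). Several four-dimensional theorems now have proofs without analysis, such as the Milnor conjecture (\cite{Ra,Sa}) and the existence of exotic compact four-manifolds with boundary (\cite{RW}). See \cite{Ma} for a survey.

Donaldson's theorem has remained outside the reach of these methods. As far as we know, every proof of it rests on the moduli spaces of some nonlinear elliptic equation. Here we give a proof that does not. To a framed link $L\subset S^3$ and a characteristic vector $c$ of its linking matrix, we attach a number $d(L,c)$, defined in terms of the grid complexes of the cables of $L$ (Definition \ref{defn:d}). We then prove the following.

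\begin{thm}\label{thm:invariance}
Suppose that surgery on $L$ is a rational homology sphere $Y$, and that $c$ induces the $\spinc$ structure $\mathfrak s$ on $Y$. Then $d(L,c)$ is a rational number $d(Y,\mathfrak s)$ which depends only on $(Y,\mathfrak s)$. We have $d(S^3)=0$.
\end{thm}

\begin{thm}\label{thm:inequality}
Let $(X,\mathfrak t)$ be a smooth connected $\spinc$ cobordism from $(Y_1,\mathfrak s_1)$ to $(Y_2,\mathfrak s_2)$, where $Y_1$ and $Y_2$ are rational homology spheres. If $b_1(X)=b_2^+(X)=0$, then
$$d(Y_2,\mathfrak s_2)\ \geq\ d(Y_1,\mathfrak s_1)+\frac{c_1(\mathfrak t)^2+b_2(X)}{4}.$$
\end{thm}

\begin{thm}[Donaldson]\label{thm:donaldson}
If the intersection form of a closed oriented smooth four-manifold is definite, then it is diagonalizable over $\Z$.
\end{thm}

Apart from standard algebra and handle theory, the proofs use three results: the combinatorial invariance of grid homology \cite{MOST}, Kirby's theorem in the form given by Fenn and Rourke \cite{Ki,FR}, and, for Theorem \ref{thm:donaldson}, the theorem of Elkies. There is no assumption on the fundamental group.

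The main step is invariance under a blow-up around $k$ strands. We reduce it to a statement about a union of Hopf fibers, and prove that statement by induction on $k$. The induction needs only one estimate: the Alexander gradings of two Hopf fibers differ by at most one. This can be read off from the generators of a grid diagram, without computing any differential.

Our construction is modeled on the link surgery formula of Manolescu and Ozsv\'ath \cite{MO}. Writing that formula as a complex of cubes goes back to N\'emethi \cite{Ne} and to Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS2}, and writing it in terms of localizations is due to Zemke \cite{Ze}. We replace its change-of-diagram maps and their higher homotopies by cabling, so that every map in our complex is an inclusion. Cables play a similar role in \cite{MN}. The device of inserting a full twist by banding with a torus link was used for Khovanov homology by Manolescu, Marengon, Sarkar and Willis \cite{MMSW}. The passage from Theorem \ref{thm:inequality} to Theorem \ref{thm:donaldson} follows \cite{OS2}.

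Two things are not proved here. We expect that $d(Y,\mathfrak s)$ equals the Ozsv\'ath-Szab\'o correction term, but we neither prove nor use this. Also, we prove the invariance of $d$, and not of the whole homology of our complexes. Thus the question of Sarkar and Wang remains open for the full module $HF^-$.

In Section \ref{section-prelims}, we recall grid complexes and derive the properties that we need. In Section \ref{section-def}, we define $d(L,c)$. In Section \ref{section-kirby}, we prove its invariance under Kirby moves. In Section \ref{section-definite}, we treat definite four-manifolds. Section \ref{section-examples} contains two examples. All coefficients are in $\F=\Z/2\Z$.

\section{Preliminaries}\label{section-prelims}

This section concerns oriented links in $S^3$, with labeled components and without framings. See \cite{MOST,OSS3} for background.

\subsection{Grid complexes}

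A grid diagram $G$ is a square grid on the torus with one $O$ and one $X$ in each row and each column, all in different squares. It represents the link obtained by joining $X$ to $O$ in each column and $O$ to $X$ in each row, with the vertical segments on top. Let $K_1,\dots,K_\ell$ be the components. Let $\OO_i\subset\OO$ and $\XX_i\subset\XX$ be the markings on $K_i$, and put $p_i=|\OO_i|$.

A generator $\x$ is a set of grid points with one point on each horizontal and each vertical circle. We take one variable $U_j$ for each marking $O_j$, and one variable $V_i$ for each component $K_i$. The complex $C(G)$ is freely generated over the polynomial ring in these variables, with
$$\partial\x=\sum_{\y}\ \sum_{r}\ \prod_{O_j\in r}U_j\ \prod_i V_i^{|r\cap\XX_i|}\cdot\y,$$
where $r$ runs over the empty rectangles from $\x$ to $\y$.

For points $a,b$ in the plane, put $\cJ(a,b)=\frac12$ if one of them lies strictly northeast of the other, and $\cJ(a,b)=0$ otherwise. Extend $\cJ$ bilinearly. The Maslov and Alexander gradings are
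\begin{equation}\label{eq:gradings}
M(\x)=\cJ(\x-\OO,\x-\OO)+1,\qquad
A_i(\x)=\cJ\Big(\x-\frac{\XX+\OO}{2},\,\XX_i-\OO_i\Big)-\frac{p_i-1}{2}.
\end{equation}
The grading $A_i$ takes values in $\Z+\frac12\sum_{j\ne i}\lk(K_i,K_j)$. A $U$ variable of $K_i$ lowers $M$ by two and $A_i$ by one, and $V_i$ raises $A_i$ by one. The differential lowers $M$ by one and preserves each $A_i$.

For a point $a$ that is not horizontally or vertically aligned with a marking of $K_i$, the number $\cJ(a,\XX_i-\OO_i)$ is minus the winding number of $K_i$ around $a$. Summing over the vertical segments of $K_j$, we get
\begin{equation}\label{eq:lk}
\cJ(\XX_j-\OO_j,\XX_i-\OO_i)=-\lk(K_i,K_j)\qquad(i\neq j).
\end{equation}

\begin{thm}[Manolescu-Ozsv\'ath-Szab\'o-Thurston, {\cite[Sections 2, 3 and 5]{MOST}}]\label{thm:most}\
\begin{enumerate}
\item Two $U$ variables of the same component act on $C(G)$ by chain homotopic maps.
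\item The complexes of two grid diagrams of a link are connected by a sequence of graded quasi-isomorphisms. Each of these is linear over the polynomial ring, possibly after two $U$ variables of one component are identified in the target.
\item Setting every $V_i$ and one $U$ variable of each component to zero gives a complex whose homology $\widehat{HL}$ is a finite-dimensional link invariant. The set of Alexander gradings in which $\widehat{HL}\neq0$ is symmetric under $A\mapsto-A$.
\item Setting all the variables to zero gives a complex with homology $\widehat{HL}\otimes\bigotimes_iE_i^{\otimes(p_i-1)}$, where $E_i$ has two generators, whose Alexander gradings are zero and minus the $i$-th basis vector.
\end{enumerate}
\end{thm}

These results are stated in \cite{MOST} for a filtered complex, of which $C(G)$ is the Rees complex. The two forms are equivalent by the graded Nakayama lemma.

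It is convenient to add to every link $J$ a split unknot $K_*$, to set its $V$ variable to $1$, and to forget its Alexander grading. We write $\cC(J)$ for the resulting complex, and we call the $U$ variables of $K_*$ {\it auxiliary}. The $2\times2$ grid shows that the homology of $\cC(\emptyset)$ is $\F[U]$, with top degree zero.

For a component $K$ of $J$, we write $\cC(J)[V_K^{-1}]$ for the localization at its $V$ variable, and $\cC(J)[U_K^{-1}]$ for the localization at all of its $U$ variables. A subscript denotes the summand in a given Alexander grading. The symbol $\simeq$ denotes a sequence of quasi-isomorphisms, each linear with respect to a substitution of variables which preserves the components and the types ($U$, $V$, auxiliary). Since localization is exact, $\simeq$ is preserved by the above localizations, and by inverting all the variables.

\subsection{The minimal model}

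Keep one $U$ variable for each component, together with the $V$ variables, and regard $C(G)$ as a free complex over this smaller ring. All variables have negative degree for the grading $M-\sum A_i$. Hence $C(G)$ is homotopy equivalent over the smaller ring to a free complex on the vector space $\widehat{HL}$. This gives a {\it minimal model} for $\cC(J)$. By Theorem \ref{thm:most}(1), inverting one $U$ variable of a component has the same effect on homology as inverting all of them. So the minimal model also computes the localizations.

Let $\supp(J)$ be the finite set of Alexander gradings of the generators of the minimal model. It is symmetric about the origin.

\begin{lemma}\label{lem:range}
If $A_K\le t$ on $\supp(J)$, then $\cC(J)\to\cC(J)[V_K^{-1}]$ is a quasi-isomorphism in grading $A_K=t$. If $A_K\geq t$ on $\supp(J)$, then the same holds for $\cC(J)\to\cC(J)[U_K^{-1}]$.
\end{lemma}

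\begin{proof}
In the minimal model, $U_K^aV_K^b\x$ has grading $t$ when $b-a=t-A_K(\x)$. In the first case $a\geq0$ forces $b\geq0$, and in the second case $b\geq 0$ forces $a\geq0$.
\end{proof}

\subsection{Merging, reversing and erasing components}

The first map we need is the usual saddle map (\cite{Sa}, \cite[Chapter 8]{OSS3}).

\begin{lemma}\label{lem:merge}
Let $J'$ be obtained from $J$ by an oriented band which merges two components $K_1$ and $K_2$ into $K$. For suitable grid diagrams, there is a chain map $\cC(J)\to\cC(J')$ which is linear with respect to the substitution $V_1,V_2\mapsto V_K$. It takes $A_1+A_2$ to $A_K$ and preserves the other gradings. It becomes the identity when all the $V$ variables are set to $1$.
\end{lemma}

\begin{proof}
We can choose diagrams which differ only in a $2\times2$ block containing no $O$, where two $X$ markings move from one diagonal to the other. Let $a$ be the center of the block. By \eqref{eq:gradings}, $M$ and the other Alexander gradings do not change. The number
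$$\nu(\x)=A_1(\x)+A_2(\x)-A_K(\x)$$
equals $1-|\x\cap\{a\}|$ if the markings move to the northeast and southwest squares, and $|\x\cap\{a\}|$ otherwise. In particular $\nu(\x)\geq0$, and we send $\x$ to $V_K^{\nu(\x)}\x$.
\end{proof}

\begin{lemma}\label{lem:reverse}
The complexes $\cC(J\cup K)$ and $\cC(J\cup -K)$ are related by $\simeq$, except that the $U$ and $V$ variables of $K$ are interchanged. The gradings $M$ and $A_K$ of the first complex give the gradings $M-2A_K+\lk(K,J)$ and $-A_K$ of the second. The other gradings agree.
\end{lemma}

\begin{proof}
We use the exclusion of variables for matrix factorizations, as in \cite{KR}. Let $O_1,X_1,\dots,O_p,X_p$ be the markings of $K$ in cyclic order. Define $(P,\partial)$ in the same way as $\cC(J\cup K)$, but with a separate variable $V_j$ for each $X_j$. Only the annuli of width one contribute to $\partial^2$, so
$$\partial^2=\sum_{j<p}u_jv_j,\qquad\text{where } u_j=U_j+U_{j+1},\quad v_j=V_j+V_p.$$
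We have $P/(v_j)=\cC(J\cup K)$ and $P/(u_j)=\cC(J\cup-K)$.

Tensor $P$ with an exterior algebra on $\xi_1,\dots,\xi_{p-1}$, where $M(\xi_j)=A_K(\xi_j)=1$, and write $\xi_j^*$ for contraction. The operator $\partial+\sum_j(v_j\xi_j^*+u_j\xi_j)$ has square zero. Taking the coefficient of $1$ gives a chain map to $P/(v_j)$. Filter by the total degree in the $v_j$ and the $\xi_j$. This filtration is finite in each grading, and its associated graded complex is the tensor product of $P/(v_j)$ with the Koszul resolution of $\F$ over $\F[v_1,\dots,v_{p-1}]$. So the map is a quasi-isomorphism. Symmetrically, the coefficient of $\xi_1\cdots\xi_{p-1}$ gives a quasi-isomorphism to $P/(u_j)$.

By \eqref{eq:gradings} and \eqref{eq:lk}, the gradings of $\x$ in the reversed diagram are $M(\x)-2A_K(\x)+\lk(K,J)-(p-1)$ and $-A_K(\x)-(p-1)$. These are the stated functions of the gradings of $\x\,\xi_1\cdots\xi_{p-1}$.
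\end{proof}

Inverting either kind of variable of a component erases that component.

\begin{lemma}\label{lem:erase}
Let $l$ be the vector of linking numbers of $K$ with the components of $J$. For every value $t$ of $A_K$,
\begin{enumerate}
\item $\cC(J)\simeq\cC(J\cup K)[V_K^{-1}]_{A_K=t}$, with $(M,A)\mapsto(M,\ A+l/2)$;
\item $\cC(J)\simeq\cC(J\cup K)[U_K^{-1}]_{A_K=t}$, with $(M,A)\mapsto(M+2t-\lk(K,J),\ A-l/2)$.
\end{enumerate}
On the right, the remaining variables of $K$ count as auxiliary.
\end{lemma}

\begin{proof}
The right side of (1) is the complex obtained by setting $V_K=1$. It does not depend on the positions of the $X$ markings of $K\cup K_*$. By \eqref{eq:gradings} and \eqref{eq:lk}, neither do the gradings $M$ and $A-l/2$.

Stabilize the diagram at each $O$ of $K$, so that this marking is replaced by two $O$ markings on a diagonal of a $2\times2$ block. Now move the $X$ markings of $K$ to the other diagonals of these blocks. This replaces $K$ by a split unlink. Finally, merge the components of the unlink into $K_*$ by trivial bands, which again requires only isotopies and moves of $X$ markings. This proves (1), and (2) follows from Lemma \ref{lem:reverse}.
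\end{proof}

\subsection{Hopf fibers}

The following estimate is our only calculation with particular links. We write $\sqcup$ for split union.

\begin{lemma}\label{lem:hopf}
Let $H=T_1\cup\dots\cup T_m$ be a union of coherently oriented fibers of the positive or the negative Hopf fibration, and let $J$ be any link. Write $A_i$ for the Alexander grading of $T_i$. On $\supp(J\sqcup H)$, we have
$$A_1=0\ \text{ if }m=1,\qquad |A_i|\le\tfrac12\ \text{ if }m=2,\qquad |A_i-A_j|\le1\ \text{ for all }m.$$
\end{lemma}

\begin{proof}
The link $H$ is the torus link $T(m,\pm m)$. Its standard grid diagram consists of $m$ squares of side $m$, each obtained from the previous one by a diagonal step. Use this as one block of a diagram for $J\sqcup H\sqcup K_*$. Up to a common sign and an additive constant, $A_i(\x)$ is the number of points of $\x$ inside the $i$-th square. So $A_i$ ranges over an interval of length at most $m$.

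The grid points inside one square and outside an adjacent one lie on one horizontal and one vertical circle, so at most two of them belong to $\x$. Hence $A_1-A_2$ ranges over an interval of length at most four.

Each $T_i$ has two $O$ markings. By Theorem \ref{thm:most}(4), the corresponding lengths for $\widehat{HL}$ are at most $m-1$ and $2$. By symmetry, these intervals can be centered at zero. Finally, any permutation of the fibers is realized by an isotopy.
\end{proof}

\section{Correction terms from cables}\label{section-def}

In this section, we assemble localizations of grid complexes over the cubes of a lattice, and define $d(L,c)$.

\subsection{Coefficient systems}

A {\it box} is a product $B=\prod_{v=1}^n[\alpha_v,\beta_v]\subset\R^n$, where $\alpha_v\le\beta_v$ are integers. We divide it into unit cubes of all dimensions.

A {\it system} $\cA$ on $B$ consists of a graded complex $\cA^\infty$ and a subcomplex $\cA(\square)$ for each cube $\square$. We require that $\cA(\square)\subset\cA(\square')$ when $\square'$ is a face of $\square$. We also require the homology of $\cA^\infty$ to be $\F$ in each degree of one coset of $2\Z$ in $\Q$, and zero in the other degrees. For subcomplexes $Z'\subset Z\subset B$, put
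$$C(Z,Z';\cA)=\bigoplus_{\square\subset Z,\ \square\not\subset Z'}\cA(\square)\otimes\square,$$
with the tensor product differential and the total degree. We denote its homology by $H_*(Z,Z';\cA)$.

A class $z\in H_{h+b}(Z,Z';\cA)$ has an image in $H_*(\cA^\infty)\otimes H_*(Z,Z';\F)$. The component of this image in $H_h(\cA^\infty)\otimes H_b(Z,Z';\F)$ is an element of $H_b(Z,Z';\F)$, which we call the $b$-dimensional {\it shadow} of $z$.

A {\it map of systems} is a quasi-isomorphism $\cA^\infty\to\cB^\infty$ which takes each $\cA(\square)$ into $\cB(\square)$. It preserves shadows. If it is a quasi-isomorphism on each $\cA(\square)$, then it induces isomorphisms on all the groups $H_*(Z,Z';\cA)$. Systems connected by a sequence of maps of the latter kind are called {\it equivalent}.

\subsection{The system of a framed link}

Let $L=L_1\cup\dots\cup L_n$ be an oriented framed link. Let $\Lambda$ be its linking matrix, which we also regard as a bilinear form on $\R^n$ with basis $e_1,\dots,e_n$, and let $\sigma$ be its signature. Let $c\in\Z^n$ satisfy $c_v\equiv\Lambda_{vv}\pmod2$. We always assume that $c=\Lambda w$ for some $w\in\Q^n$, and we put $c^2=w^T\Lambda w$. Thus $c$ is the first Chern class of a $\spinc$ structure on the trace of $L$ whose restriction to the boundary is torsion. Define
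$$c(x)=c+2\Lambda x,\qquad q(x)=\frac{c(x)^2-\sigma}{4}.$$

Given a box $B$, let $L^B$ be the cable of $L$ which has one parallel copy of $L_v$, taken with respect to the framing, for each unit interval in $[\alpha_v,\beta_v]$. We call these copies {\it strings}. To each string of $L_v$ we assign the Alexander grading $s_v$, where
\begin{equation}\label{eq:s}
s=\tfrac12\,c\Big(\frac{\alpha+\beta}{2}\Big).
\end{equation}
This lies in the correct coset of $\Z$, because the linking number of such a string with the rest of $L^B$ is $(\Lambda(\beta-\alpha))_v-\Lambda_{vv}$.

\begin{defn}\label{defn:system}
Let $\square=\prod_v\square_v$ be a cube of $B$. In $\cC(L^B)$, invert the $U$ variables of the strings of $L_v$ whose intervals lie to the left of $\square_v$, and the $V$ variables of those whose intervals lie to the right of $\square_v$, for every $v$. The summand in Alexander grading $s$ is $\cA_B(\square)$. The complex $\cA_B^\infty$ is defined in the same way, with all the variables inverted. We grade these complexes by $M+q(\alpha)$.
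\end{defn}

Thus if $\square_v$ is a point, every string of $L_v$ has one kind of variable inverted. If $\square_v$ is a unit interval, exactly one string of $L_v$ is left alone. By Lemma \ref{lem:erase}, $\cA_B$ is a system. By Theorem \ref{thm:most}, its equivalence class does not depend on the grid diagram. It does not depend on the labeling of the strings either, since they can be permuted by an isotopy.

\begin{lemma}\label{lem:restrict}
If $B'\subset B$ are boxes, then the restriction of $\cA_B$ to $B'$ is equivalent to $\cA_{B'}$, with the same grading.
\end{lemma}

\begin{proof}
It is enough to remove one interval from an end of $[\alpha_v,\beta_v]$. We erase the corresponding string by Lemma \ref{lem:erase}. At the right end, $s$ changes by $-\Lambda e_v/2$, as \eqref{eq:s} requires, while $M$ and $\alpha$ do not change. At the left end, $s$ changes by $\Lambda e_v/2$, and $M$ drops by
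$$2s_v-(\Lambda(\beta-\alpha))_v+\Lambda_{vv}=c(\alpha)_v+\Lambda_{vv}=q(\alpha+e_v)-q(\alpha).\qedhere$$
\end{proof}

So we may enlarge a box whenever we wish. We may also take $B'$ to be a single cube $\square$. Let $x$ be its lowest corner, $x_\square$ its center, and $L_\square$ the sublink of $L$ given by its directions. Then
\begin{equation}\label{eq:cube}
\cA_B(\square)\simeq\cC(L_\square)_{c(x_\square)/2},\quad\text{with the grading raised by }q(x).
\end{equation}
In particular, the homology at a vertex $x$ is $\F[U]$, with top degree $q(x)$.

\subsection{Definition of $d$}

For a linear subspace $N\subset\R^n$, let $N_R$ be its closed $R$-neighborhood. Let $D_r$ be the open ball of radius $r$ about the origin. We call $N$ {\it maximal} if $\Lambda$ is positive semidefinite on $N$, $N\cap\ker\Lambda=0$, and $\dim N=b^+(\Lambda)$, the number of positive eigenvalues. Note that any subspace on which $\Lambda$ is positive semidefinite has dimension at most $b^+(\Lambda)$ modulo $\ker\Lambda$.

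\begin{defn}\label{defn:d}
Let $N$ be a subspace of dimension $b$. The triple $(L,c,N)$ {\bf carries} $h\in\Q$ if there is an $R$ with the following property. For arbitrarily large $r$, there are a box $B$, subcomplexes $Z'\subset Z\subset B$ with $Z\subset N_R$ and $Z'\cap D_r=\emptyset$, and a class
$$z\in H_{h+b}(Z,Z';\cA_B)$$
whose $b$-dimensional shadow is non-zero in $H_b(N_R,N_R\setminus D_r;\F)\cong\F$.

We define $d(L,c)$ to be the supremum of the numbers carried by $(L,c,N)$, over all maximal $N$.
\end{defn}

The condition on the shadow can be restated as follows. Fix any linear map $\pi:\R^n\to\R^b$ which is injective on $N$. When $r$ is large compared to $R$, the condition holds if and only if $\pi$ takes the shadow to the generator of $H_b(\R^b,\R^b\setminus0;\F)$.

Replacing $c$ by $c(x)$, for $x\in\Z^n$, translates the systems. Reversing the orientation of $L_v$ and the sign of $c_v$ reflects them, by Lemma \ref{lem:reverse}; the gradings agree because they agree at the vertices. Neither operation changes $d$.

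\begin{lemma}\label{lem:split}
Let $O$ be a $0$-framed unknot split from $L$, and extend $c$ by zero. Let $\pi$ be the projection which forgets the new coordinate.
\begin{enumerate}
\item If $(L,c,N)$ carries $h$, then so does $(L\sqcup O,c,\pi^{-1}N)$.
\item If $(L\sqcup O,c,N)$ carries $h$ and $\pi$ is injective on $N$, then $(L,c,\pi N)$ carries $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a box $B\times I$. The strings of $O$ form a split unlink, and they are taken in Alexander grading zero. Define a system $\cA_0$ on $B$ by using this cable and inverting no variable of these strings, except in $\cA_0^\infty$. By Lemmas \ref{lem:range} and \ref{lem:hopf}, the inclusion $\cA_0(\square)\subset\cA_{B\times I}(\square\times e)$ is a quasi-isomorphism for every cell $e$ of $I$. Taking $e$ to be a vertex shows that $\cA_0$ is equivalent to $\cA_B$. Hence $\cA_{B\times I}$ is equivalent to the pull-back of $\cA_B$ under $\pi$.

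For (1), take the product of $z$ with the fundamental class of $(I,\partial I)$, where $I\supset[-r,r]$. For (2), push $z$ forward by $\pi$. Since $\pi$ is proper on $N_R$, the distance from the origin to $\pi Z'$ tends to infinity with $r$.
\end{proof}

\begin{prop}\label{prop:finite}
If $\Lambda$ is non-degenerate, then the supremum defining $d(L,c)$ is attained, and is a rational number.
\end{prop}

\begin{proof}
The numbers carried lie in $q(0)+2\Z$. We show that they are bounded above, and that there is at least one. All constants below depend only on $L$ and $c$.

Fix a negative definite subspace $P$ of dimension $n-b^+(\Lambda)$. It is complementary to every maximal $N$. Given $z$ as in Definition \ref{defn:d}, let $Z''$ be the union of the cubes of $Z$ disjoint from $P$. For large $r$ we have $Z'\subset Z''$, and the image of $z$ in $H_{h+b}(Z,Z'';\cA_B)$ has non-zero shadow. The function $q$ is bounded above on the cubes meeting $P$. By \eqref{eq:cube}, the homology of $\cA_B(\square)$ for these cubes vanishes above a fixed degree. This bounds $h$.

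For existence, we claim that $\cA_B(\square)\to\cA_B^\infty$ is an isomorphism on homology in degrees below $\min_\square q-C$, where the minimum is taken over the vertices. Fix a point on a horizontal circle of a grid, away from the grid points, and count the empty rectangles whose boundary contains it. This gives a homotopy between the monomials of the two adjacent rows. So each product $U_KV_K$ acts on homology in the same way as an auxiliary variable $U$. Therefore the homology of $\cC(L_\square)_t$ is finitely generated over $\F[U]$, and inverting $U$ has the same effect on it as inverting all the variables. This proves the claim when $t=c(x_\square)/2$ lies in a bounded set.

By Lemma \ref{lem:range}, multiplication by $V_v$ is a quasi-isomorphism when $t_v$ is large, and multiplication by $U_v$ is one when $-t_v$ is large. This reduces the general case to the bounded case. Up to a bounded error, the degree shift is $2\sum_v\min(t_v,0)$, where $v$ runs over the directions of $\square$, and this differs from $\min_\square q-q(x)$ by a bounded amount. The claim follows.

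Now take $N$ maximal and positive definite. Then $q$ is bounded below on $N_R$. By the claim, for one sufficiently negative $h$, a cellular approximation of any large disk in $N$ is the shadow of a class of degree $h+b$.
\end{proof}

\section{Invariance under Kirby moves}\label{section-kirby}

In this section, we prove Theorem \ref{thm:invariance}.

Let $W$ be an oriented unknot bounding a disk which meets $L$ transversely, and let $\epsilon=\pm1$. The {\it blow-up} $L'$ of $L$ is obtained by giving the framed strands through the disk a full twist of sign $\epsilon$, and adding $W$ with framing $\epsilon$. Put $l_v=\lk(L_v,W)$. The map
$$\iota(x)=(x,\,-\epsilon\,l\cdot x)$$
identifies $(\R^n,\Lambda)$ with the orthogonal complement of $e_W$ for the new form $\Lambda'$. A characteristic vector $c'$ of $L'$ is determined by the odd number $\kappa=c'_W$ and its restriction $c$ to this complement, through $c'_v=c_v+\epsilon\kappa l_v$. The vectors $c$ and $c'$ induce the same $\spinc$ structure on the surgered manifold.

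\begin{thm}[Kirby \cite{Ki}, Fenn-Rourke \cite{FR}; see {\cite[Section 5.3]{GS}}]\label{thm:kirby}
Up to isotopy, every orientation preserving diffeomorphism between the surgeries on two framed links is induced by a sequence of blow-ups, their inverses, and isotopies.
\end{thm}

So our goal is the following.

\begin{prop}\label{prop:move}
We have $d(L',c')=d(L,c)$.
\end{prop}

\subsection{Surgery on a Hopf fiber}

Consider fibers of a Hopf fibration with pairwise linking number $\epsilon$. Surgery with framing $\epsilon$ on one fiber turns the others into an unlink. We first prove the algebraic counterpart of this fact.

Let $H$ consist of $k+2m$ coherently oriented fibers. We call $k$ of them $T_1,\dots,T_k$. The others are the strings of an $\epsilon$-framed unknot $W$, indexed by the unit intervals of $I=[-m,m]$. Let $\tau\in\Z+\frac{k+1}{2}$, and assume $m>|\tau|+k+1$. Let $J$ be any link.

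For a cell $e$ of $I$, localize $\cC(J\sqcup H)$ at the strings of $W$ as in Definition \ref{defn:system}, and let $\cD(e)$ be the summand in which all these strings have Alexander grading $\tau$. We keep all the Alexander gradings of $J$ and of the $T_i$. Put
$$S=C(I;\cD)\quad\text{if }\epsilon=-1,\qquad\qquad S=C(I,\partial I;\cD)\quad\text{if }\epsilon=1.$$
The variables of $J$ and of the $T_i$ act on $S$. We write $U_i$, $V_i$ and $A_i$ for the variables and the grading of $T_i$.

\begin{lemma}\label{lem:base}
Suppose $k\le1$, and put $y_0=\lfloor-\epsilon\tau\rfloor$. If $\epsilon=-1$, the inclusion $\cD(y_0)\to S$ is a quasi-isomorphism. If $\epsilon=1$, the map $S\to\cD(y_0)$ which takes the coefficient of $[y_0,y_0+1]$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
On the edge $[y,y+1]$, erase all the strings of $W$ but one. What remains of $H$ is an unknot or a Hopf link, and the remaining string has Alexander grading $t=\tau+\epsilon(y+\frac12)$. This is an integer if $k=0$, and lies in $\Z+\frac12$ if $k=1$. By Lemmas \ref{lem:range} and \ref{lem:hopf}, the inclusion of $\cD([y,y+1])$ in $\cD(y)$ is a quasi-isomorphism when $t\geq0$, and its inclusion in $\cD(y+1)$ is one when $t\le0$. We have $\epsilon t<0$ for $y<y_0$, and $\epsilon t\geq0$ for $y\geq y_0$.

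If $\epsilon=-1$, every edge cancels its endpoint farther from $y_0$, and only the vertex $y_0$ remains. If $\epsilon=1$, every edge other than $[y_0,y_0+1]$ cancels its endpoint nearer to $y_0$. Only the edge $[y_0,y_0+1]$ remains, and it includes quasi-isomorphically in $\cD(y_0)$.
\end{proof}

\begin{lemma}\label{lem:key}
For every $k$ and every $i$, the maps $S\to S[V_i^{-1}]$ and $S\to S[U_i^{-1}]$ are quasi-isomorphisms in grading $A_i=\tau$.
\end{lemma}

\begin{proof}
We treat $V_i$. The proof for $U_i$ is the same, with $U$ and $V$ interchanged and the order of the Alexander gradings reversed. It is enough to show that
\begin{equation}\label{eq:claim}
V_i:H_*(S)_{A_i=t-1}\longrightarrow H_*(S)_{A_i=t}\quad\text{is an isomorphism for all }t>\tau.
\end{equation}
We prove this by induction on $k$.

\subsection*{Case 1. $k=1$.}
By Lemma \ref{lem:base}, we may replace $S$ by $\cD(y_0)$, where $y_0=-\epsilon\tau$. By Lemma \ref{lem:erase}, this is $\cC(J\sqcup T_1)$, with $A_1$ raised by $-\epsilon y_0=\tau$. By Lemma \ref{lem:hopf}, all the generators of its minimal model then have $A_1=\tau$, and \eqref{eq:claim} follows.

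\subsection*{Case 2. $k\geq2$.}
We form $S$ from the minimal model of $\cC(J\sqcup H)$. Then $S$ is free over the polynomial ring in the $U_i$ and $V_i$. It has a homogeneous basis on which the $A_i$ are bounded and, by Lemma \ref{lem:hopf}, satisfy $|A_i-A_j|\le1$.

Statement \eqref{eq:claim} says that $(S/V_i)_{A_i=t}$ is acyclic for $t>\tau$. Suppose this fails, and let $p>\tau$ be the largest value of $t$ for which it fails for some $i$. We may assume $i=1$. So
$$Q=(S/V_1)_{A_1=p}$$
is not acyclic. It is a free complex over $\F[U_2,V_2]$, graded by $A_2$. It has a basis of elements $U_1^a\x$, where $\x$ is a basis element of $S$ with $A_1(\x)=p+a\geq p$. Therefore
\begin{equation}\label{eq:bound}
A_2\geq p-1\quad\text{on a basis of }Q.
\end{equation}

Inverting $V_2$ or $U_2$ erases $T_2$. By Lemma \ref{lem:erase}, in each grading $A_2$ this turns $S$ into the corresponding complex for $k-1$, with $\tau$ and $A_1$ shifted by the same amount $\pm\frac12$. The assumption on $m$ still holds. By induction, $Q[V_2^{-1}]$ and $Q[U_2^{-1}]$ are both acyclic.

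For $t\le p-1$, we have $Q_{A_2=t}=Q[U_2^{-1}]_{A_2=t}$, by \eqref{eq:bound}. For large $t$, we have $Q_{A_2=t}=Q[V_2^{-1}]_{A_2=t}$. So there is a largest $t$ for which $Q_{A_2=t}$ is not acyclic, and it satisfies $t\geq p$. Then $V_2:Q_{A_2=t}\to Q_{A_2=t+1}$ is not a quasi-isomorphism. In other words,
$$\big(S/(V_1,V_2)\big)_{A_1=p,\ A_2=t+1}$$
is not acyclic. But this complex is a summand of the cokernel of the injective map $V_1$ on $(S/V_2)_{A_2=t+1}$, and the latter complex is acyclic because $t+1>p$. This is a contradiction.
\end{proof}

\subsection{The two inequalities}

We now prove Proposition \ref{prop:move} in two steps.

\subsection*{Step 1. Blowing up.}\

Suppose that $(L,c,N)$ carries $h$. Put $N'=\iota N$ if $\epsilon=-1$, and $N'=\iota N\oplus\R e_W$ if $\epsilon=1$. If $N$ is maximal, so is $N'$. We show that $(L',c',N')$ carries $h$, which gives $d(L',c')\geq d(L,c)$.

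Let $B$, $Z'\subset Z$ and $z$ be as in Definition \ref{defn:d}, and put $J=L^B$. Suppose that $J$ meets the disk bounded by $W$ in $k$ points, with signs $\eta_1,\dots,\eta_k$. Put
$$\tau=\frac{\kappa+l\cdot(\alpha+\beta)}{2},$$
and choose $I=[-m,m]$ with $m$ large compared to $r$ and all the data so far. Take $H$ as above, but reverse $T_i$ when $\epsilon\eta_i=-1$, so that $\lk(T_i,W)=\eta_i$.

The $T_i$ form the closure of a full twist of sign $\epsilon$, with axis $W$. Place this closed braid beside the $k$ strands of $J$, and join the $i$-th strand to $T_i$ by a band, in the standard nested way. The result is the cable $(L')^{B\times I}$. Each of the bands merges two different components.

Define a system $\cB$ on $B\times I$ from $\cC(J\sqcup H)$. We localize at the strings of $J$ and $W$ as in Definition \ref{defn:system}, and leave the $T_i$ alone. We take Alexander grading $s$ on $J$, $\tau$ on the strings of $W$, and $\epsilon\eta_i\tau$ on $T_i$. Let $\cB'$ be obtained from $\cB$ by also inverting the $V$ variables of the $T_i$. Put
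$$\widetilde Z=Z\times I,\qquad
\widetilde Z'=\begin{cases}Z'\times I&\text{if }\epsilon=-1,\\ (Z'\times I)\cup(Z\times\partial I)&\text{if }\epsilon=1.\end{cases}$$
We have maps
\begin{equation}\label{eq:blowup}
H_*(Z,Z';\cA_B)\ \cong\ H_*(\widetilde Z,\widetilde Z';\cB')\ \xleftarrow{\ \cong\ }\ H_*(\widetilde Z,\widetilde Z';\cB)\ \longrightarrow\ H_*(\widetilde Z,\widetilde Z';\cA'),
\end{equation}
where $\cA'$ is the system of $(L',c')$ on $B\times I$. We describe them from left to right.

In $\cB'$ the $T_i$ are erased. This changes $\tau$ to $\tau_0=\tau-\frac12\sum\eta_i=\frac\kappa2+l\cdot\alpha$. Put $y_0=-\epsilon\tau_0-\frac12$. The restriction of $\cB'$ to $B\times\{y_0\}$ is equivalent to $\cA_B$, up to a shift of degree. The first isomorphism is then given by Lemma \ref{lem:base} with $k=0$.

The second map is the inclusion. It is an isomorphism by Lemma \ref{lem:key}, applied to one $T_i$ at a time; for the reversed components we use Lemma \ref{lem:reverse} and the statement about $U_i$. For both of these isomorphisms, we localize the lemma at the variables of $J$, and filter by the cubes of $Z$.

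The third map is given by Lemma \ref{lem:merge}, once for each band. After merging, a string of $L_v$ has Alexander grading $s_v+\epsilon l_v\tau$, and a string of $W$ has grading $\tau$. These are the values that \eqref{eq:s} prescribes for $(L',c')$. So the merges define a map of systems, up to equivalence.

Let $z'$ be the image of $z$ under \eqref{eq:blowup}. Its shadow is the product of the shadow of $z$ with the class of a point if $\epsilon=-1$, and with the fundamental class of $(I,\partial I)$ if $\epsilon=1$.

Next we find its degree. On coefficients, the first map raises $M$ by a number $g$, which is the top Maslov grading of the homology of $\cB'$ at the vertex $(\alpha,y_0)$. The other two maps preserve $M$. The top Maslov grading of the homology of $\cA'$ at this vertex is also $g$, since in both cases erasing everything except the strings of $W$ leaves the same complex, with no shift in $M$. Now $c'(\alpha,y_0)$ restricts to $c(\alpha)$ on $e_W^\perp$, and its value on $e_W$ is $2\tau_0+2\epsilon y_0=-\epsilon$. Hence
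$$q'(\alpha,y_0)=\frac{c(\alpha)^2+\epsilon-(\sigma+\epsilon)}{4}=q(\alpha).$$
So $\cA'$ is graded by $M-g+q(\alpha)$, and $z'$ has degree $h+\dim N'$.

It remains to check the support of $z'$.

\subsection*{Case 1. $\epsilon=1$.}
Here $\widetilde Z\subset N'_R$, and $\widetilde Z'$ misses $D_r$. So $z'$ is the required class.

\subsection*{Case 2. $\epsilon=-1$.}
Here we have to push $z'$ towards $N'$. Consider the function $c'(x,y)_W=\kappa+2(l\cdot x-y)$. By \eqref{eq:cube} and Lemma \ref{lem:range}, there is a constant $C$, depending only on $L'$, with the following property. If this function is at least $C$ at the center of $\square\times[y,y+1]$, then $\cA'(\square\times[y,y+1])\subset\cA'(\square\times\{y\})$ is a quasi-isomorphism. If it is at most $-C$, the same holds for the face $\square\times\{y+1\}$.

Let $Z_1$ be the union of the cubes $\square\times[y,y+1]\subset\widetilde Z$ at whose centers the function has absolute value less than $C$, and put $Z_1'=Z_1\cap\widetilde Z'$. If $C$ is large enough in terms of $l$, then the part of $Z_1$ over each open cube of $Z$ is its product with a non-empty interval. Every edge of $I$ outside this interval cancels its endpoint farther from the interval. Therefore
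$$H_*(Z_1,Z_1';\cA')\cong H_*(\widetilde Z,\widetilde Z';\cA'),$$
and we can lift $z'$. The set $Z_1$ lies in a neighborhood of $N'$ whose radius does not depend on $r$, and $Z_1'$ misses $D_r$. The shadow of the lift projects to the shadow of $z$. This completes Step 1.

\subsection*{Step 2. Blowing down.}\

Suppose that $(L',c',N')$ carries $h$, where now $N'$ is any maximal subspace. We will undo the twist by a second blow-up, and then cancel the two unknots against each other.

Let $W'$ be a copy of $W$ bounding a parallel disk, with the opposite orientation. Blow up $L'$ along $W'$ with sign $-\epsilon$, and choose the value $-\kappa$ for the characteristic vector on $W'$. The two twists cancel. We get
$$L''=L\cup W\cup W',\qquad c''=(c,\kappa,-\kappa),$$
where $W$ and $W'$ have framings $\epsilon$ and $-\epsilon$, have linking number zero, and cobound an annulus disjoint from $L$. By Step 1, $(L'',c'',N'')$ carries $h$ for a maximal subspace $N''$ which either is orthogonal to $e_{W'}$ or contains it.

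Use coordinates $(x,y,y')$ on $\R^{n+2}$, and put $f=e_W+e_{W'}$. This vector has square zero, its orthogonal complement is the hyperplane $y=y'$, and $f^\perp/f$ is $(\R^n,\Lambda)$. We have $q''(x,y,y)=q(x)$.

We claim that $f\notin N''+\ker\Lambda''$. Indeed, $f$ pairs non-trivially with $e_{W'}$. This proves the claim if $N''$ is orthogonal to $e_{W'}$. It also proves it if $e_{W'}\in N''$, because a vector of square zero in a semidefinite subspace is orthogonal to that subspace. It follows that $N''\not\subset f^\perp$, since otherwise $N''+\R f$ would be too large a semidefinite subspace. It also follows that $N''\cap f^\perp$ projects injectively to $\R^n$, and that its image $N$ meets $\ker\Lambda$ trivially. Thus $N$ is maximal, of dimension $\dim N''-1$.

Let $z$ be a class for $(L'',c'',N'')$ as in Definition \ref{defn:d}. After enlarging the box, we may assume that it has the form $B\times I\times I$. The band sum of $W$ and $W'$ along an arc in the annulus is a $0$-framed unknot $O$, split from $L$. Parallel copies of this band merge each string of $W$ with the string of $W'$ indexed by the same interval. They turn $(L'')^{B\times I\times I}$ into $(L\sqcup O)^{B\times I}$. By \eqref{eq:s}, the merged strings have Alexander grading zero. So Lemma \ref{lem:merge} gives, up to equivalence, a degree preserving map $\mu$ from the system $\cA''$ of $L''$ to the system $\cA$ of $L\sqcup O$, in the sense that
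$$\mu\big(\cA''(\square\times e\times e)\big)\subset\cA(\square\times e)\qquad\text{for every cell $e$ of $I$.}$$

Define a chain map $\Delta:C_*(I\times I)\to C_{*-1}(I)$ by
$$[y,y+1]\times[y,y+1]\mapsto[y,y+1],\qquad \{y\}\times[y,y+1]\mapsto\{y\},\qquad[y-1,y]\times\{y\}\mapsto\{y\},$$
and by sending all the other cells to zero. It is a cellular approximation to the intersection with the line $y'=y+\frac12$. Whenever a cell is sent to $e$, that cell contains $e\times e$. Therefore $\mu\otimes(\mathrm{id}\times\Delta)$ is a chain map
$$C(B\times I\times I;\cA'')\longrightarrow C(B\times I;\cA)$$
of degree $-1$.

Identify $\R^{n+1}$ with $f^\perp$. The image of $z$ has degree $h+\dim(N''\cap f^\perp)$. Since $N''$ is transverse to $f^\perp$, it is supported in a neighborhood of $N''\cap f^\perp$ whose radius does not depend on $r$. The distance from its boundary to the origin tends to infinity with $r$. Its shadow is a cellular approximation to the intersection of the shadow of $z$ with a hyperplane parallel to $f^\perp$, so it represents the fundamental class of $N''\cap f^\perp$. Hence $(L\sqcup O,c,N''\cap f^\perp)$ carries $h$. By Lemma \ref{lem:split}(2), so does $(L,c,N)$.

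Thus $d(L,c)\geq d(L',c')$, and Proposition \ref{prop:move} is proved.

\begin{proof}[\bf Proof of Theorem \ref{thm:invariance}]
Two characteristic vectors of $L$ induce the same $\spinc$ structure on $Y$ exactly when they differ by an element of $2\Lambda\Z^n$. We have seen that this does not affect $d$, and neither do the orientations of the components. Invariance now follows from Theorem \ref{thm:kirby} and Proposition \ref{prop:move}, and rationality from Proposition \ref{prop:finite}. For the empty link, the box is a point and its complex is $\cC(\emptyset)$, so $d(S^3)=0$.
\end{proof}

\section{Definite four-manifolds}\label{section-definite}

We deduce the remaining theorems by following a class through a handle decomposition.

\begin{proof}[\bf Proof of Theorem \ref{thm:inequality}]
Present $(Y_1,\mathfrak s_1)$ by $(L^1,c^1)$, with linking matrix $\Lambda^1$ and trace $X^1$. Choose a maximal $N^1$ such that $(L^1,c^1,N^1)$ carries $h=d(Y_1,\mathfrak s_1)$. Decompose $X$ into handles of index one, two and three, with $a$ one-handles and $a'$ three-handles.

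Let $L^0$ be a $0$-framed unlink of $a$ components, split from $L^1$, and let $E$ be the span of its coordinate directions. Surgery on $L^1\sqcup L^0$ gives the level of $X$ above the one-handles. By Lemma \ref{lem:split}(1), the triple $(L^1\sqcup L^0,\,(c^1,0),\,N^1\oplus E)$ carries $h$.

Let $L$ be obtained by adding the attaching circles of the two-handles, and let $\Lambda$ be its linking matrix. Surgery on $L$ gives $Y_2\#^{a'}(S^1\times S^2)$. Let $\widehat X$ be the union of $X^1$ with the one-handles and the two-handles. Its rational intersection form is the sum of $\Lambda^1$, the form of $X$, and a zero form. The trace of $L$ is obtained from $\widehat X$ by surgery on $a$ circles, one through each one-handle, and $H_2(\widehat X;\R)=E^\perp/E$. Since $b_1(X)=0$, we have $E\cap\ker\Lambda=0$. Therefore
$$b^+(\Lambda)=b^+(\Lambda^1)+a,\qquad\sigma(\Lambda)=\sigma(\Lambda^1)-b_2(X).$$
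As $\Lambda^1$ is non-degenerate, it follows that $N^1\oplus E$ is maximal for $\Lambda$.

Glue the $\spinc$ structure $(c^1,0)$ on the trace of $L^1\sqcup L^0$ to the restriction of $\mathfrak t$ to the two-handle cobordism. We get a characteristic vector $c$ of $L$, which is torsion on the boundary. It vanishes on $E$, so its square can be computed in $E^\perp/E$, and $c^2=(c^1)^2+c_1(\mathfrak t)^2$.

Consider a box for $L$ with $\alpha_v=\beta_v=0$ for all the new components. These components have no strings. So the system of $(L,c)$ on this box is the system of $L^1\sqcup L^0$, with the grading raised by
$$\delta=\frac{c^2-\sigma(\Lambda)}{4}-\frac{(c^1)^2-\sigma(\Lambda^1)}{4}=\frac{c_1(\mathfrak t)^2+b_2(X)}{4}.$$
Hence $d(L,c)\geq h+\delta$.

Finally, present $(Y_2,\mathfrak s_2)$ by $(L^2,c^2)$, and let $L^3$ be a split $0$-framed unlink of $a'$ components. By Theorem \ref{thm:kirby} and Proposition \ref{prop:move}, we have $d(L,c)=d(L^2\sqcup L^3,(c^2,0))$. The directions of $L^3$ span the kernel of the linking matrix, so a maximal subspace for $L^2\sqcup L^3$ projects injectively onto a maximal subspace for $L^2$. By Lemma \ref{lem:split}(2), $d(Y_2,\mathfrak s_2)\geq d(L,c)\geq h+\delta$.
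\end{proof}

We use the following characterization of the diagonal lattice.

\begin{thm}[Elkies, \cite{El}]\label{thm:elkies}
A positive definite unimodular lattice of rank $n$ in which every characteristic vector has square at least $n$ is isomorphic to $\Z^n$.
\end{thm}

\begin{proof}[\bf Proof of Theorem \ref{thm:donaldson}]
We may assume that the manifold $X$ is connected and negative definite. Surgery on loops representing a basis of $H_1(X;\Z)$ modulo torsion does not change the intersection form, so we may also assume $b_1(X)=0$. Removing two balls gives a cobordism from $S^3$ to $S^3$. By Theorem \ref{thm:inequality},
$$c_1(\mathfrak t)^2+b_2(X)\le0$$
for every $\spinc$ structure $\mathfrak t$. Every characteristic vector of the intersection form is the image of some $c_1(\mathfrak t)$, so Theorem \ref{thm:elkies} applies to the negative of this form.
\end{proof}

\section{Examples}\label{section-examples}

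We illustrate the definition with two presentations of the Poincar\'e homology sphere. In both of them the linking matrix is negative definite, so $N=0$, and we look for a cycle whose shadow is a point.

\subsection{The $E_8$ plumbing}
Let $L$ be the link of the negative definite $E_8$ plumbing, and let $c=0$. Then $q(0)=2$. Take the box to be the origin. Its cable is empty, and the top class of $\cC(\emptyset)$ shows that $d(L,c)\geq2$.

\subsection{The trefoil}
The same manifold is $(-1)$-surgery on the left-handed trefoil. With $c=1$, we get $q(x)=x-x^2$, so no single vertex gives a class of positive degree. Theorem \ref{thm:invariance} says that a class of degree two must nevertheless exist.

Take $B=[0,1]$. The cable is the trefoil itself, in Alexander grading zero. Its complex is quasi-isomorphic to the familiar complex over $\F[U,V]$ with generators $\x_1,\x_0,\x_{-1}$, where $A(\x_j)=j$, $M(\x_j)=j+1$, and
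$$\partial\x_1=V\x_0,\qquad\partial\x_{-1}=U\x_0.$$
We invert $V$ at the vertex $0$, and $U$ at the vertex $1$. Then
$$z=\x_0\otimes[0,1]+V^{-1}\x_1\otimes\{0\}+U^{-1}\x_{-1}\otimes\{1\}$$
is a cycle of degree two. Its shadow is a point, because $V^{-1}\x_1+U^{-1}\x_{-1}$ generates $H_2(\cA_B^\infty)$.

In any box, the homology of the coefficients lies in degrees at most zero at the vertices, and at most one on the edges. So there is no class of higher degree, and $d=2$. This agrees with the Ozsv\'ath-Szab\'o correction term of the Poincar\'e sphere \cite{OS2}.

\begin{thebibliography}{MMSW}

\bibitem[D1]{D1} S. K. Donaldson, {\it An application of gauge theory to four-dimensional topology}, J. Differential Geom. {\bf 18} (1983), 279--315.

\bibitem[D2]{D2} S. K. Donaldson, {\it The orientation of Yang-Mills moduli spaces and 4-manifold topology}, J. Differential Geom. {\bf 26} (1987), 397--428.

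\bibitem[El]{El} N. D. Elkies, {\it A characterization of the $\Z^n$ lattice}, Math. Res. Lett. {\bf 2} (1995), 321--326.

\bibitem[FR]{FR} R. Fenn and C. Rourke, {\it On Kirby's calculus of links}, Topology {\bf 18} (1979), 1--15.

\bibitem[Fr]{Fr} K. A. Fr{\o}yshov, {\it The Seiberg-Witten equations and four-manifolds with boundary}, Math. Res. Lett. {\bf 3} (1996), 373--390.

\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, {\it 4-manifolds and Kirby calculus}, Grad. Stud. Math. {\bf 20}, Amer. Math. Soc., 1999.

\bibitem[KR]{KR} M. Khovanov and L. Rozansky, {\it Matrix factorizations and link homology}, Fund. Math. {\bf 199} (2008), 1--91.

\bibitem[Ki]{Ki} R. Kirby, {\it A calculus for framed links in $S^3$}, Invent. Math. {\bf 45} (1978), 35--56.

\bibitem[Ma]{Ma} C. Manolescu, {\it From knots to four-manifolds}, arXiv:2601.05425.

\bibitem[MMSW]{MMSW} C. Manolescu, M. Marengon, S. Sarkar and M. Willis, {\it A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds}, Duke Math. J. {\bf 172} (2023), 231--311.

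\bibitem[MN]{MN} C. Manolescu and I. Neithalath, {\it Skein lasagna modules for 2-handlebodies}, J. Reine Angew. Math. {\bf 788} (2022), 37--76.

\bibitem[MO]{MO} C. Manolescu and P. Ozsv\'ath, {\it Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

\bibitem[MOS]{MOS} C. Manolescu, P. Ozsv\'ath and S. Sarkar, {\it A combinatorial description of knot Floer homology}, Ann. of Math. {\bf 169} (2009), 633--660.

\bibitem[MOST]{MOST} C. Manolescu, P. Ozsv\'ath, Z. Szab\'o and D. Thurston, {\it On combinatorial link Floer homology}, Geom. Topol. {\bf 11} (2007), 2339--2412.

\bibitem[MOT]{MOT} C. Manolescu, P. Ozsv\'ath and D. Thurston, {\it Grid diagrams and Heegaard Floer invariants}, arXiv:0910.0078.

\bibitem[Ne]{Ne} A. N\'emethi, {\it Lattice cohomology of normal surface singularities}, Publ. Res. Inst. Math. Sci. {\bf 44} (2008), 507--543.

\bibitem[OS1]{OS1} P. Ozsv\'ath and Z. Szab\'o, {\it Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. {\bf 159} (2004), 1027--1158.

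\bibitem[OS2]{OS2} P. Ozsv\'ath and Z. Szab\'o, {\it Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. {\bf 173} (2003), 179--261.

\bibitem[OSS1]{OSS1} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, {\it Combinatorial Heegaard Floer homology and nice Heegaard diagrams}, Adv. Math. {\bf 231} (2012), 102--171.

\bibitem[OSS2]{OSS2} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, {\it A spectral sequence on lattice homology}, Quantum Topol. {\bf 5} (2014), 487--521.

\bibitem[OSS3]{OSS3} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, {\it Grid homology for knots and links}, Math. Surveys Monogr. {\bf 208}, Amer. Math. Soc., 2015.

\bibitem[Ra]{Ra} J. Rasmussen, {\it Khovanov homology and the slice genus}, Invent. Math. {\bf 182} (2010), 419--447.

\bibitem[RW]{RW} Q. Ren and M. Willis, {\it Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.

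\bibitem[Sa]{Sa} S. Sarkar, {\it Grid diagrams and the Ozsv\'ath-Szab\'o tau-invariant}, Math. Res. Lett. {\bf 18} (2011), 1239--1257.

\bibitem[SW]{SW} S. Sarkar and J. Wang, {\it An algorithm for computing some Heegaard Floer homologies}, Ann. of Math. {\bf 171} (2010), 1213--1236.

\bibitem[Ze]{Ze} I. Zemke, {\it Bordered manifolds with torus boundary and the link surgery formula}, arXiv:2109.11520.

\bibitem[Zh]{Zh} B. Zhan, {\it Combinatorial proofs in bordered Heegaard Floer homology}, Algebr. Geom. Topol. {\bf 16} (2016), 2571--2636.

\end{thebibliography}

\end{document}
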